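\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\pa{\partial}
\def\cF{\mathcal F}
\def\cG{\mathcal G}
\def\cH{\mathcal H}
\def\cD{\mathcal D}
\def\TV{\mathrm{TV}}
\def\err{\mathfrak e}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\avv}[1]{\langle\!\langle #1\rangle\!\rangle}

\title[Numerical convergence rate in the presence of shocks]
{Numerical convergence rate in the presence of shocks:
$2\times2$ balance laws and the $p$-system with damping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the fully discrete Lax--Friedrichs (HLL) finite volume scheme,
at a fixed Courant number, for genuinely nonlinear $2\times2$ balance
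laws such as the $p$-system with damping. For initial data of small
total variation, we prove that the $L^1$ error is bounded by a power of
the mesh size. Nothing is assumed on the shocks of the exact solution or
on the total variation of the numerical one. The numerical values only
have to stay in a fixed small ball. This holds automatically once the
flux and the source are suitably extended outside the range of the exact
solution. The proof combines the relative entropy method with an
induction on scales around each numerical shock.
\end{abstract}

\maketitle

\section{Introduction}

In the diffusive scaling, the $p$-system with damping is
\begin{equation}\label{psys}
\pa_t\tau-\pa_xu=0,\qquad \varepsilon^2\pa_tu+\pa_xp(\tau)=-\alpha u,
\end{equation}
where $\tau$ is the specific volume, $u$ the velocity and $\alpha\ge0$
the friction coefficient. If $p'<0$ and $p''\ne0$, it is a strictly
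hyperbolic and genuinely nonlinear system of the form
\begin{equation}\label{sys}
\pa_tU+\pa_xf(U)=g(U),\qquad U(t,x)\in\R^2,\quad x\in\R .
\end{equation}

A discretization of \eqref{psys} with mesh size $h$ has two limits,
$\varepsilon\to0$ and $h\to0$. Berthon, Bessemoulin-Chatard and Mathis
\cite{BBM} obtained a rate for the first one, by adapting the relative
entropy estimate of Lattanzio and Tzavaras \cite{LT} to a semi-discrete
HLL scheme. For the second limit, relative entropy gives a rate as long
as the exact solution is smooth \cite{JR,CMS}. We are concerned with
what happens after shocks have formed.

For scalar laws, Kuznetsov \cite{Ku} proved the rate $h^{1/2}$. For
systems with small $BV$ data, rates are known for the Glimm scheme
\cite{BM} and for vanishing viscosity \cite{BY}, and the semi-discrete
upwind scheme converges \cite{Bi}. These results rest on a bound for the
total variation of the approximation. For fully discrete schemes such a
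bound can fail, because a shock resonates with the grid and emits
oscillations \cite{BBJ}. The same resonances lead to Diophantine
conditions in the theory of discrete shock profiles \cite{LY}. Bressan,
Chiri and Shen \cite{BCS} describe the convergence of the
Lax--Friedrichs and Godunov schemes as a major open problem, and this
instability as a fundamental obstruction to a priori error estimates.
They turn to a posteriori estimates instead; see also \cite{GS,GK}.

For $2\times2$ systems, compensated compactness gives convergent
subsequences of bounded approximations \cite{DiP}. The weak-$BV$
uniqueness theorem of Chen, Krupa and Vasseur \cite{CKV} and the recent
trace theorem of Talamini \cite{Ta} offer a way to identify the limit,
but this route gives no rate. The H\"older stability estimate of Chen,
Faile and Krupa \cite{CFK} is quantitative, but concerns exact
solutions.

The purpose of this article is to prove the a priori estimate
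$$
\|U_h(t)-U(t)\|_{L^1}\le C\,h^{1/2500}
$$
for the three-point HLL scheme, with $\Delta t/h$ fixed, for every
genuinely nonlinear system \eqref{sys} and for data of small total
variation (Theorem~\ref{main}). To our knowledge, no a priori rate was
available for this scheme in this class. The exact solution may contain
infinitely many interacting shocks, of any speeds.

The result has three limitations. The exponent is far from the expected
value $1/2$. For \eqref{psys}, the constants depend on $\varepsilon$.
Finally, the numerical values must stay in a small ball that does not
depend on $h$. We prove this last property when $f$ and $g$ are
redefined, by an explicit formula, away from the values of the exact
solution. For the original flux it remains a hypothesis.

We compare $U_h$, in a weighted relative entropy, with a front tracking
approximation whose shocks are shifted. This framework is that of
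\cite{CKV}, the control of the shifts by the $L^1$ theory is taken from
\cite{CFK}, and a viscous version appears in \cite{CKaV}. The difficulty
is to bound the relative entropy that leaves a numerical shock. A
discrete form of the contraction estimates of Kang, Vasseur and Wang
\cite{KV,KVW} bounds this flux by $\sigma^N$ for a shock of strength
$\sigma$. This is small, but does not tend to zero with $h$. The main
new step shows that a bound $d$ at a distance of $d^{-200}$ cells from
the shock improves to $d^{1.02}$ at a larger distance, because the
genuine nonlinearity of the other family destroys the emitted
oscillations. It uses singular entropies as in \cite{PT}, an interaction
inequality of Varadhan's type (see \cite{GP}), and a Hopf--Lax
functional. The last of these is inspired by the proof in \cite{DOW}
that an entropy inequality makes the potential a viscosity solution.

Section 2 collects the entropies and the known results that we need. In
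Section 3 we state the main theorem and derive it from an estimate for a
single shock. That estimate is proved in Section 4. Section 5 returns to
\eqref{psys}.

\section{Entropies and entropy solutions near a constant state}

Let $f,g$ be $C^\infty$ near a state $U_*$ with $g(U_*)=0$. We assume
that $Df$ has real eigenvalues $\lambda_1<\lambda_2$ and that both
fields are genuinely nonlinear. After an affine change of unknown,
$$
U_*=0,\qquad f(0)=0,\qquad Df(0)=\mathrm{diag}(\lambda_1^0,\lambda_2^0),
\qquad \pa_{11}f_1(0)=\pa_{22}f_2(0)=1 .
$$
We fix the parameters of the scheme, $\lambda>\max_i|\lambda_i^0|$ and
$0<\nu<1/\lambda$.

Write $B_r$ for the ball of radius $r$ centred at $0$. Let
$\zeta\in C_c^\infty(B_2)$ equal $1$ on $B_1$, and let
$K=1+|D^2f(0)|$. For $\kappa>0$ we set
\begin{equation}\label{ext}
\tilde f=f+\frac K\kappa\Big(1-\zeta\Big(\frac U{\kappa_0\kappa}\Big)\Big)
\begin{pmatrix}-U_1U_2^2\\ U_2U_1^2\end{pmatrix},\qquad
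\tilde g=\zeta\Big(\frac{4U}{\kappa}\Big)g .
\end{equation}
These functions coincide with $f,g$ near $0$. Fix $\kappa_0\le1/4$ small
in terms of $K$ and $\zeta$. Then, for small $\kappa$, both $f$ and
$\tilde f$ satisfy
\begin{equation}\label{struct}
|D^kf|\le M_k\kappa^{2-k}\quad(k\ge2),\qquad
|\pa_{ii}f_i-1|\le1/10\qquad\text{on }B_{10\kappa},
\end{equation}
with $M_k$ independent of $\kappa$. The error analysis uses only
\eqref{struct}, so it applies to either pair.

A constant is \emph{structural} if it depends only on
$\lambda_i^0,\lambda,\nu$ and the $M_k$. We choose first a large
structural constant $C_1$, and then a small $\kappa$. The constants in
$O(\kappa)$ are structural. Other constants $c,C$ may depend on
$\kappa$, $g$, the final time and the support of the data. They never
depend on $h$ or on the strength of a wave.

In the variable $U/\kappa$, the flux is linear up to $O(\kappa)$ in every
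$C^k$ norm. Hence there are Riemann coordinates $(w,z)$, equal to
$(U_1,U_2)$ up to the same relative error, in which the entropy pairs
$(\vartheta,q)$ are the solutions of $q_w=\lambda_1\vartheta_w$,
$q_z=\lambda_2\vartheta_z$. We work in the square $|w|,|z|\le5\kappa$.

\begin{lemma}\label{entropies}
There is an entropy $\eta$ with $D^2\eta=I+O(\kappa)$ and with $D^3\eta$
bounded by a structural constant. There are entropy pairs
$(\Theta_k,\Xi_k)$, $|k|\le5\kappa$, smooth in $(k,U)$, such that
$$
\Theta_k=1+O(\kappa),\quad \Xi_k/\Theta_k=\lambda_2^0+O(\kappa),\quad
\pa_k(\Xi_k/\Theta_k)\ge\tfrac12,\quad
\Xi_k=\lambda_2\Theta_k\ \text{on }\{z=k\}.
$$
The same holds with $(w,\lambda_1)$ in place of $(z,\lambda_2)$.
\end{lemma}

\begin{proof}
Entropies solve
$(\lambda_1-\lambda_2)\vartheta_{wz}+\pa_z\lambda_1\vartheta_w
-\pa_w\lambda_2\vartheta_z=0$. In the scaled variables this reads
$\vartheta_{wz}=O(\kappa)\cdot\nabla\vartheta$. Its Goursat problem is
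solved by iteration, and the solution is $O(\kappa)$-close in $C^k$ to
that of $\vartheta_{wz}=0$. The data $w^2/2$ and $z^2/2$ on the axes
give $\eta$. For $\Theta_k$, prescribe the value $1$ on $\{w=0\}$ and
the equation $(\lambda_2\Theta_k)_w=\lambda_1\pa_w\Theta_k$ on
$\{z=k\}$. The flux can then be normalized by $\Xi_k=\lambda_2\Theta_k$
on $\{z=k\}$, and
$$
\Xi_k-\lambda_2(w,k)\Theta_k=\int_k^z\big(\lambda_2(w,z')-\lambda_2(w,k)\big)
\pa_z\Theta_k\,dz'
$$
is $O(\kappa^2)$ in the scaled $C^1$ norm. Thus
$\pa_k(\Xi_k/\Theta_k)=\pa_z\lambda_2(w,k)+O(\kappa)\ge1/2$.
\end{proof}

It follows that, for a function $\phi$ and a level $k_1$,
\begin{equation}\label{kin}
\vartheta(U)=\int_{k_1}^{z}\phi(k)\Theta_k(U)\,dk,\qquad
q(U)=\int_{k_1}^{z}\phi(k)\Xi_k(U)\,dk
\end{equation}
is an entropy pair. If $\phi$ is nondecreasing, differentiation gives
$|\nabla\vartheta|\le C\sup|\phi|$ and $D^2\vartheta\ge-C\sup|\phi|$.

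With $q$ the flux of $\eta$, the relative quantities are
\begin{gather*}
\eta(U|V)=\eta(U)-\eta(V)-\nabla\eta(V)\cdot(U-V),\qquad
f(U|V)=f(U)-f(V)-Df(V)(U-V),\\
q(U|V)=q(U)-q(V)-\nabla\eta(V)\cdot(f(U)-f(V)).
\end{gather*}

We use three classical facts on functions of small total variation.

\smallskip\noindent
(F1) \emph{Glimm's estimates} \cite[Ch.~7]{Br}. Attach to a jump the
strengths $(\sigma_1,\sigma_2)$ of its Riemann problem, measured by the
variation of $\lambda_i$ and positive for rarefactions. Glimm's
functional $\Upsilon$ is equivalent to the total variation. Suppose that
two consecutive jumps $\sigma',\sigma''$ are merged into one jump
$\sigma$, and let $\cD$ be the sum of $|\sigma_i'\sigma_j''|$ over their
approaching waves. Then $|\sigma_i-\sigma_i'-\sigma_i''|\le C\cD$, and
$\Upsilon$ decreases by at least
$\cD+\sum_i\big||\sigma_i|-|\sigma_i'|-|\sigma_i''|\big|$.

\smallskip\noindent
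(F2) \cite[Ch.~8 and Thm.~2.9]{Br}. For $g=0$, entropy solutions form an
$L^1$-Lipschitz semigroup $\mathsf S_t$. Every $L^1$-Lipschitz path
$\psi$ in its domain satisfies
$$
\|\psi(t)-\mathsf S_t\psi(0)\|_{L^1}\le C\int_0^t\liminf_{\theta\downarrow0}
\theta^{-1}\|\psi(s+\theta)-\mathsf S_\theta\psi(s)\|_{L^1}\,ds .
$$

\noindent
(F3) \cite{DH,CG}. Given $T$, the entropy solutions of \eqref{sys} with
data $V\in L^1$ of small enough total variation form an $L^1$-Lipschitz
flow $\mathsf P_t$, $t\le T$. It satisfies
$\TV(\mathsf P_tV)\le C\,\TV(V)$ and
$\|\mathsf P_tV-\mathsf S_tV-tg(\mathsf S_tV)\|_{L^1}\le Ct^2(1+\|V\|_{L^1})$.

\section{Fully discrete finite volume scheme and numerical convergence rate}

Consider cells of size $h$ centred at $x_j=jh$. Let $\Delta t=\nu h$,
$t_n=n\Delta t$, and let $U_j^0$ be the cell averages of $U_0$. The
scheme is
\begin{equation}\label{scheme}
\begin{aligned}
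U_j^{n+1}&=(\cH U^n)_j+\Delta t\,g(U_j^{n+1}),\\
(\cH U)_j&=U_j-\frac\nu2\big(f(U_{j+1})-f(U_{j-1})\big)
+\frac{\lambda\nu}2(U_{j+1}-2U_j+U_{j-1}).
\end{aligned}
\end{equation}
We denote by $U_h$ the associated piecewise constant function.

\begin{theorem}\label{main}
There is $\kappa>0$, depending only on $f,\lambda,\nu$, with the
following property. For every $T>0$ there is $\delta_0>0$ such that, for
every compactly supported $U_0$ with $\TV(U_0)\le\delta_0$ and all small
$h$, the entropy solution $U$ of \eqref{sys} satisfies
\begin{equation}\label{rate}
\max_{t_n\le T}\|U_h(t_n)-U(t_n)\|_{L^1(\R)}\le C\,h^{1/2500}
\end{equation}
in each of the following two cases.
\begin{itemize}
\item[(i)] $U_h$ solves \eqref{scheme} and has values in $B_{2\kappa}$
up to time $T$.
\item[(ii)] $U_h$ solves \eqref{scheme} with the extensions
$\tilde f,\tilde g$ of \eqref{ext}. No assumption is made on $U_h$.
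\end{itemize}
The constant $C$ depends only on $f,g,\lambda,\nu,T$ and the size of the
support of $U_0$.
\end{theorem}

The proof relies on two results, a discrete entropy balance and an
estimate near one shock. In both, $U_h$ has values in $B_{2\kappa}$. We
may replace $T$ by the last grid time before it.

Write $(\cH U)_j=\sum_{i=-1}^1\mathcal M_i(U_{j+i})$, where
$\mathcal M_0(U)=(1-\lambda\nu)U$ and
$\mathcal M_{\pm1}(U)=\frac\nu2(\lambda U\mp f(U))$. For an entropy pair
$(\vartheta,q)$, set
$$
\vartheta_0=(1-\lambda\nu)\vartheta,\qquad
\vartheta_{\pm1}=\frac\nu2(\lambda\vartheta\mp q),\qquad
\Pi[\vartheta]_j=\vartheta((\cH U)_j)-\sum_i\vartheta_i(U_{j+i}).
$$
On each space-time cell, let $\hat\vartheta$ be affine in $t$ between
$\vartheta(U_j^n)$ and $\vartheta(U_j^{n+1})$. Let $\hat q$ be affine in
$x$ between the numerical fluxes at the two interfaces, the one at
$x_{j+1/2}$ being
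$\nu^{-1}(\vartheta_{-1}(U_j^n)-\vartheta_1(U_{j+1}^n))$. Then
\begin{equation}\label{balance}
\pa_t\hat\vartheta+\pa_x\hat q=S[\vartheta],\qquad
\Delta t\,S[\vartheta]=\Pi[\vartheta]_j^n+\vartheta(U_j^{n+1})
-\vartheta((\cH U^n)_j).
\end{equation}
On the same cell, put
$$
\mu=|U_{j+1}^n-U_j^n|^2+|U_j^n-U_{j-1}^n|^2+h .
$$
The pair $(\hat\vartheta,\hat q)$ differs from $(\vartheta,q)(U_h)$ by at
most $C\sqrt\mu\,\sup|\nabla\vartheta|$.

\begin{lemma}\label{discrete}
Let $p_{m,0}=1-\lambda\nu$ and
$p_{m,\pm1}=\frac\nu2(\lambda\mp\lambda_m^0)$. Then
\begin{equation}\label{variance}
\Pi[\eta]_j=-\frac{1+O(\kappa)}2\sum_{m=1}^2\sum_{i<i'}p_{m,i}\,p_{m,i'}
(U_{j+i}-U_{j+i'})_m^2 .
\end{equation}
In particular $hS[\eta(\cdot|V)]\le-c\mu+Ch$. If an entropy satisfies
$|\nabla\vartheta|\le K'$ and $D^2\vartheta\ge-K'$, then
$hS[\vartheta]\le CK'\mu$.
\end{lemma}

By approximation, the last bound also applies to \eqref{kin} with a
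discontinuous nondecreasing $\phi$.

Given a Lipschitz curve $X$, we use the moving frame
$$
P[\vartheta](t,x)=\hat\vartheta(t,X(t)+x),\qquad
J[\vartheta](t,x)=(\hat q-X'(t)\hat\vartheta)(t,X(t)+x),
$$
in which $\pa_tP+\pa_xJ=S$. Consider a $1$-shock $(U_-,U_+)$ with speed
$s$ and size $\sigma=\lambda_1(U_-)-\lambda_1(U_+)$. The weighted flux
of relative entropy leaving the strip of half-width $x$ around $X$ is
$$
\cF_x(t)=J[\eta(\cdot|U_+)](t,x)-e^{C_1\sigma}J[\eta(\cdot|U_-)](t,-x).
$$
We write $\xi=X'-s$, and call $X$ \emph{admissible} if $|\xi|\le4\kappa$.
From now on,
$$
\delta=h^{1/1200},\qquad \rho=h^{1/4}=\delta^{300}.
$$

\begin{proposition}\label{shock}
There is $\sigma_0>0$ such that the following holds for small $h$. For
every $1$-shock in $B_\kappa$ with $0\le\sigma\le\sigma_0$ and every
point $(t_*,x_*)$, there is an admissible curve with $X(t_*)=x_*$ such
that, for every interval $I\subset[t_*,T]$,
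$$
\int_I\big(\cF_\rho+\delta^{0.03}\sigma\xi^2\big)\,dt\le C\delta^3|I|+C\rho .
$$
\end{proposition}

By the reflection $x\mapsto-x$, the same holds for $2$-shocks, with the
weight $e^{C_1\sigma}$ on the right side.

\begin{proof}[Proof of Theorem \ref{main}]
We prove (i) in Steps 1--3 and (ii) in Step 4.

\smallskip\noindent\emph{Step 1: a shifted front tracking approximation.}
We construct a piecewise constant function $\psi$. Each of its jumps,
called a front, carries a label $i\in\{1,2\}$. Its \emph{strength} is
$\sigma_i$ and its \emph{defect} is $|\sigma_{3-i}|$. It is a rarefaction
if $\sigma_i>0$ and a shock otherwise.

Start from $U_0$ sampled on a mesh of size $\delta^2$. At each time
$n\delta$, do the following.
\begin{itemize}
\item[(R1)] If $n\ge1$, replace $\psi$ by $\psi+\delta g(\psi)$.
\item[(R2)] Merge all the jumps that lie in the same cell of this mesh.
\item[(R3)] Split each jump into its two waves, and each rarefaction
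into the smallest possible number of fronts of strength at most $\delta$.
\end{itemize}
Between these times, an $i$-shock follows the curve given by
Proposition~\ref{shock} for the $i$-wave of its Riemann problem, issued
from its point of creation. An $i$-rarefaction with right state $U_r$
has speed $\lambda_i(U_r)+C_2\mathsf d$. Here $\mathsf d$ is the sum of
its own defect and those of all the fronts to its left. For large $C_2$,
consecutive $i$-rarefactions move apart.

Two consecutive fronts \emph{approach} if their labels are $(2,1)$, or if
their labels agree and one of them is a shock. As soon as approaching
fronts are within distance $2\rho$, we merge them at the position of the
left one. If the labels agree and $\cD<\delta^3$, we keep the result as
a single front with that label. Otherwise we split it into two fronts
without defect. Simultaneous interactions are treated in any order.

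Operation (R1) changes the strengths of a jump by at most $C\delta$ times
its size. By (F1), no other operation increases $\Upsilon$. Hence
$\Upsilon\le C\delta_0$. If $\omega_n$ is the decrease of $\Upsilon$
during the $n$-th time interval, then $\sum_n\omega_n\le C$. The support
of $\psi$ stays bounded. Within one time interval we have the following
bounds.

The number of fronts is $O(\delta^{-2})$ and does not increase. So there
are $O(\delta^{-2})$ mergers without splitting, and the total defect that
they create is $O(\delta)$. There are $O(\delta^{-3})$ other interactions
with equal labels. Each of them adds $O(\delta^{-2})$ pairs of fronts in
the order $(2,1)$, and each interaction with different labels removes one
such pair. So there are $O(\delta^{-5})$ interactions, and
$O(\delta^{-6})$ \emph{events} (interactions or restarts) in $[0,T]$.

Two rarefactions with the same label never interact. Thus, at an
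interaction, the sum of $(\sigma-\delta)_+$ over all strengths $\sigma$
grows by at most $C\cD$ plus the defect that disappears. This sum is zero
after (R3), and therefore
\begin{equation}\label{rarsize}
\sum_{\rm rarefactions}\sigma^2\le C(\delta+\omega_n).
\end{equation}

\smallskip\noindent\emph{Step 2: the relative entropy.}
Define
$$
a(t,x)=\exp\Big(C_1\Upsilon(t)-C_1\sum_{\text{jumps left of }x}
(|\sigma_1|-|\sigma_2|)\Big),
$$
which lies in $[1/2,2]$ if $\delta_0$ is small. By (F1), a merger does
not increase $a$ outside the interval between the two jumps. Let
$\hat\eta_V$ and $\hat U$ be the interpolants of $\eta(U_h|V)$ and $U_h$.
By convexity, $\hat\eta_V\ge c|\hat U-V|^2$. Set
$$
E(t)=\frac1{2\rho}\int_{-\rho}^{\rho}\int_\R a(t,x-y)\,
\hat\eta_{\psi(t,x-y)}(t,x)\,dx\,dy .
$$
We have $E(0)\le C\delta^2$. An interaction increases $E$ by at most
$C\rho$, and (R2), (R3) increase it by at most $C\delta^2$. Between
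events, $E'$ is the average over $y$ of
\begin{equation}\label{dE}
\sum_{\rm fronts}\big(a_rJ[\eta(\cdot|U_r)]-a_lJ[\eta(\cdot|U_l)]\big)(t,y)
+\int a(t,x-y)\,S[\eta(\cdot|\psi(t,x-y))]\,dx,
\end{equation}
each $J$ being computed in the frame of its front. Here
\begin{equation}\label{source}
S[\eta(\cdot|V)]=\frac{\Pi[\eta]}{\Delta t}+D^2\eta(V)g(V)\cdot(\hat U-V)
+O\big(|\hat U-V|^2+\sqrt\mu\big).
\end{equation}
All integrals are over a bounded set, and on this set $\iint\mu\le Ch$ by
Lemma~\ref{discrete}.

Consider a $1$-rarefaction of strength $\sigma$, and put
$j(U|V)=q(U|V)-X'\eta(U|V)$. Normalize the eigenvector $r_1$ by
$r_1\cdot\nabla\lambda_1=1$. Since $D^2\eta\,r_1$ is a left eigenvector,
$$
r_1\cdot\nabla_Vj(U|V)=-D^2\eta(V)r_1\cdot\big(f(U|V)+(\lambda_1(V)-X')(U-V)\big).
$$
Up to errors of the order of $\sigma(\sigma+\delta)$ and of the defect,
we get
$$
a_rj(U|U_r)-a_lj(U|U_l)=-a_r\sigma\big(D^2\eta\,r_1\cdot f(U|U_l)+C_1j(U|U_l)\big).
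$$
With $v=U-U_l$ and a structural constant $C_0$, the last bracket is at
least
$$
0.4\,v_1^2-C_0|v||v_2|+\tfrac12C_1(\lambda_2^0-\lambda_1^0)v_2^2
-C_1O(\kappa)|v|^2 .
$$
This is nonnegative by the choice of $C_1$ and $\kappa$. The
$2$-rarefactions are symmetric. Replacing $J$ by $j(U_h|\cdot)$ costs
$C\delta^{-2}(h/\rho)^{1/2}$ in total. By \eqref{rarsize}, rarefactions
and defects contribute at most $C\delta$ to $\int E'$.

Now consider the shocks. We discard a time $C\rho$ after each event.
Since $E'\le C\delta^{-2}$, this costs $C\rho\delta^{-8}$. At the
remaining times, every shock is at distance more than $2\rho$ from its
neighbours. Indeed, a non-approaching pair that contains a shock has
labels $(1,2)$, and separates at a speed bounded below. We use
\eqref{balance} to move the two fluxes of a shock in \eqref{dE} from $y$
to $\pm\rho$. The terms in $\Pi[\eta]$ that appear cancel exactly those
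of the last integral of \eqref{dE} over $|x-X|<\rho$. These strips are
disjoint, and $\Pi[\eta]\le0$ elsewhere. The other errors are $O(\rho)$
for each shock and each interval between events. By
Proposition~\ref{shock}, the shocks and $\Pi[\eta]$ together contribute
at most
$$
-\tfrac12\delta^{0.03}\int\sum_{\rm shocks}|\sigma|\xi^2\,dt
+C\delta^3\delta^{-2}+C\rho\delta^{-8}.
$$

It remains to treat the linear term in \eqref{source}. Put
$\varphi=aD^2\eta(\psi)g(\psi)$; we omit the translation by $y$.
Operation (R1) changes $E$ by at most
$-\delta\int\varphi\cdot(\hat U-\psi)\,dx+C\delta E+C\delta^2$. During
the $n$-th interval, $\varphi$ and $\psi$ vary by $O(\delta+\omega_n)$ in
$L^1$. Also $\TV(\varphi)\le C$ and $\pa_t\hat U+\pa_x\hat f=O(1)$. So
$\int\varphi\cdot(\hat U-\psi)\,dx$ varies by $O(\delta+\omega_n)$, and
the two linear terms cancel up to $O(\delta(\delta+\omega_n))$. A last,
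incomplete interval contributes $O(\delta)$. Gr\"onwall's lemma gives
\begin{equation}\label{Ebound}
\sup_{t\le T}E(t)+\delta^{0.03}\int_0^T\sum_{\rm shocks}|\sigma|\xi^2\,dt\le C\delta .
\end{equation}
In particular $\|U_h(t_n)-\psi(t_n)\|_{L^1}\le C\delta^{1/2}$.

\smallskip\noindent\emph{Step 3: comparison with the exact solution.}
Comparing each front with its exact Riemann solution and using
\eqref{rarsize}, we see that the integrand in (F2) is at most
$C(\sum_{\rm shocks}|\sigma||\xi|+\delta+\omega_n)$. An interaction
changes $\psi$ by $O(\rho)$ in $L^1$, and (R2) by $O(\delta^2)$. We apply
(F2) on each time interval and sum the errors with (F3). By
\eqref{Ebound} and the Cauchy--Schwarz inequality,
$$
\|\psi(t)-U(t)\|_{L^1}\le C\delta+C\int_0^T\sum_{\rm shocks}|\sigma||\xi|\,dt
\le C\delta^{0.485}\le Ch^{1/2500}.
$$
This proves (i).

\smallskip\noindent\emph{Step 4: an invariant region.}
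For small $\delta_0$, the exact solution stays where
$(\tilde f,\tilde g)=(f,g)$. So it suffices to show that the set
$\mathcal K=\{|w|\le\kappa,\ |z|\le\kappa\}\subset B_{2\kappa}$, defined
with the Riemann coordinates of $\tilde f$, is invariant under the
scheme. The side $w=\pm\kappa$ is an integral curve of the second
eigenvector. Along it,
$$
\frac{d^2U_1}{dU_2^2}=\frac{\pa_{22}\tilde f_1}{\lambda_2^0-\lambda_1^0}+O(\kappa)
=\frac{\pa_{22}f_1(0)\mp2K}{\lambda_2^0-\lambda_1^0}+O(\kappa).
$$
The same computation applies to $z=\pm\kappa$, and shows that
$\mathcal K$ is strictly convex.

Let $l\ne0$ be a linear form and $V$ its unique maximizer on
$\mathcal K$. If $V'$ maximizes $l\circ\mathcal M_i$, then
$l\,D\mathcal M_i(V')$ lies in the normal cone at $V'$. This cone is
generated by left eigenvectors of $D\mathcal M_i(V')$, whose eigenvalues
are positive. So it contains $l$, and $V'=V$. For values $U_j$ in
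$\mathcal K$ we deduce $l((\cH U)_j)\le\sum_il(\mathcal M_i(V))=l(V)$,
that is, $(\cH U)_j\in\mathcal K$. Finally, $U_j^{n+1}$ either equals
$(\cH U^n)_j$ or lies in the support of $\tilde g$, which is contained in
$\mathcal K$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{discrete}]
The function $\Pi[\eta]$ vanishes to second order on constant triples. In
the scaled variables it is $O(\kappa)$-close in $C^2$ to the
corresponding function for the flux $Df(0)U$ and the entropy $|U|^2/2$.
The latter is the quadratic form in \eqref{variance}.

Next let $\vartheta$ be a convex entropy. At $\mathcal M_i(U)$, the
function $\vartheta_i\circ\mathcal M_i^{-1}$ has gradient
$\nabla\vartheta(U)$ and Hessian $D^2\vartheta\,(D\mathcal M_i)^{-1}$.
This Hessian is nonnegative, because both factors are diagonal in the
eigenbasis of $Df$. For $U,V\in B_{3\kappa}$, the segment from
$\mathcal M_i(V)$ to $\mathcal M_i(U)$ has its preimage in $B_{4\kappa}$.
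Hence
$$
\vartheta_i(U)-\vartheta_i(V)\ge\nabla\vartheta(V)\cdot
(\mathcal M_i(U)-\mathcal M_i(V)).
$$
Taking $U=U_{j+i}$, $V=(\cH U)_j$ and summing over $i$ gives
$\Pi[\vartheta]\le0$; this is Bouchut's argument \cite{Bo}. The last
claim follows by applying it to $\vartheta+2K'\eta$.
\end{proof}

\section{Relative entropy flux around a numerical shock}

This section proves Proposition~\ref{shock}. We measure $t$ and $x$ in
units of $h$. Cells then have size $\nu\times1$, and the factor $h$ in
front of $S$ in Lemma~\ref{discrete} disappears. In the frame of a curve
$X$, we write $v=U_h-U_\pm$ for $\pm x>0$. On each side, $w$, $z$ and the
levels $k$ are measured from the values at $U_\pm$. We set
$$
\Lambda=\sigma^{-5},\qquad N=10^6,
$$
and take $\sigma_0$ as small as needed.

We first construct entropy pairs $(\eta^\sharp_\pm,q^\sharp_\pm)$ that
vanish to second order at $U_\pm$ and satisfy
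$$
\|\eta_\pm^\sharp\|_{C^2}\le\Lambda,\qquad
q_\pm^\sharp-s\eta_\pm^\sharp\ge2|U-U_\pm|^2 .
$$
Solve the Goursat problem with $\vartheta=0$ on $\{w=0\}$ and
$\vartheta_w=w(\lambda_1-s)$ on $\{z=0\}$. On the latter line,
$\lambda_1-s$ has slope at least $1/2$ and vanishes at some $k_*$ with
$|k_*|\ge c\sigma$. Hence, on this line,
$$
q-s\vartheta\ge\tfrac14\int_0^wk(k-k_*)^2dk\ge k_*^2w^2/72 .
$$
So $q-s\vartheta\ge c\sigma^2w^2-C|z||U-U_\pm|$ everywhere. The pair
\eqref{kin} with $\phi(k)=k$ and $k_1=0$ has $q-s\vartheta\ge cz^2$. We
add $C\sigma^{-2}$ times this pair, and multiply the sum by
$C\sigma^{-2}$.

Put $\cG_x=J[\eta_+^\sharp](x)+J[\eta_-^\sharp](-x)$. Young's inequality
gives
\begin{equation}\label{coerc}
\cG_x+\Lambda^3\xi^2\ge|v(x)|^2+|v(-x)|^2+\xi^2-\Lambda^3(\mu(x)+\mu(-x)).
\end{equation}

The flux decreases as one moves away from the shock. Let
$0\le\theta\le\Lambda^{-2}$, and let $X,\tilde X$ be admissible with
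$|X-\tilde X|\le R-r$. Let $\Omega$ be the union of the two regions
between $X\pm r$ and $\tilde X\pm R$. For a weight $\chi(t)\ge0$,
Lemma~\ref{discrete} gives
\begin{equation}\label{mono}
\int\chi(\tilde\cF_R+\theta\tilde\cG_R)+c\iint_\Omega\chi\mu\le
\int\chi(\cF_r+\theta\cG_r+ChR)+C\iint_\Omega|\chi'|(|v|^2+\mu),
\end{equation}
where tildes refer to $\tilde X$. If $\chi$ is the indicator of an
interval, the last term is replaced by $CR$.

For $0<d\le\sigma^N$, we say that $H(d)$ holds if there is an admissible
curve with $|X(t_*)-x_*|\le r$ such that, for every time interval $I$,
$$
\int_I\big(\cF_r+\theta(\cG_r+\Lambda^3\xi^2)\big)dt\le d|I|+\frac rd,
\qquad\text{where } r=d^{-200},\quad\theta=d^{1/200}.
$$

\begin{lemma}\label{start}
Let $r_0=\sigma^{-2}$. There is an admissible curve with
$|X(t_*)-x_*|\le C$ such that, for every interval $I$,
$$
\int_I(\cF_{r_0}+c\sigma\xi^2)\,dt\le(\sigma^{N+1}+Chr_0)|I|+Cr_0 .
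$$
If $h\le\sigma^{400N}$, then $H(\sigma^N)$ holds.
\end{lemma}

\begin{lemma}\label{improve}
If $d\le\sigma^N$ and $h\le d^{400}$, then $H(d)$ implies $H(d^{1.02})$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{shock}]
Let $d_*=\delta^3=h^{1/400}$. In the present units, the radius $\rho$ is
$d_*^{-300}$. By \eqref{mono}, we may increase a much smaller radius to
this value, and translate the curve so that $X(t_*)=x_*$.

If $\sigma\le d_*$, take a straight line of speed $s$, for which
$\cF_0=O(\sigma)$. If $\sigma^N\le d_*<\sigma$, use the first part of
Lemma~\ref{start}. If $\sigma^N>d_*$, start from $H(\sigma^N)$ and apply
Lemma~\ref{improve} until $H(d)$ holds with $d_*^{1.02}<d\le d_*$. Then
$\theta\ge\delta^{0.03}$ and $r/d\le d_*^{-206}$. Apply \eqref{mono} from
$r$ to $2r$, then \eqref{coerc} at $2r$, then \eqref{mono} with
$\theta=0$ up to $d_*^{-300}$. Since $\mu$ is constant on cells, the
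dissipation in \eqref{mono} absorbs $\theta\Lambda^3\mu(\pm2r)$.
\end{proof}

We now prove the two lemmas.

\begin{proof}[Proof of Lemma \ref{start}]
\emph{Step 1: an approximate profile.}
Let $\cH$ act on functions of $x\in\R$. We look for $\bar U$ with
$\cH\bar U\approx\bar U(\cdot-\nu s)$. Taylor expansion and one
integration lead to
$$
f(\bar U)-f(U_-)-s(\bar U-U_-)=b\,\bar U'
+\sum_{m=2}^{N+2}\pa_x^m\big(\alpha_m\bar U+\beta_mf(\bar U)\big),\qquad
b=\frac{\lambda-\nu s^2}2>0,
$$
with bounded constants $\alpha_m,\beta_m$. Let $r_1,r_2$ be eigenvectors
at $U_-$ with $r_1\cdot\nabla\lambda_1=1$, so that
$U_+-U_-=-\sigma r_1+O(\sigma^2)$. Substitute
$$
\bar U=U_-+y(U_+-U_-)+\sigma^2y(1-y)\mathsf p(y)r_2,\qquad
y'=\sigma y(1-y)\mathsf n(y),\quad y(0)=\tfrac12 .
$$
By the Rankine--Hugoniot relation, every term is divisible by
$\sigma^2y(1-y)$. The equation becomes
$$
(\lambda_2-\lambda_1)(U_-)\,\mathsf p\,r_2+b\,\mathsf n\,r_1
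=\tfrac12D^2f(U_-)(r_1,r_1)+\sigma\mathcal N .
$$
Here $\mathcal N$ is a smooth function of $y\in[0,1]$, of
$\mathsf p,\mathsf n$ and of finitely many of their derivatives,
uniformly in $\sigma$. Performing $N+2$ Picard iterations leaves a
residual $O(\sigma^{N+2})$ in $C^1$. We obtain
\begin{equation}\label{profile}
\mathsf n=\frac1{2b}+O(\sigma),\quad \bar U'=-\sigma y'(r_1+O(\sigma)),\quad
|\cH\bar U-\bar U(\cdot-\nu s)|\le C\sigma^{N+2}y'.
\end{equation}
Moreover $|y''|\le C\sigma y'$, $|\bar U''|\le C\sigma^2y'$ and
$y'\le C\sigma e^{-c\sigma|x|}$.

\smallskip\noindent\emph{Step 2: the relative entropy balance.}
In this proof only, set $V_j^n=\bar U(j-X_n)$ and $v_j=U_j^n-V_j^n$. Put
$$
\nabla_j^2=|v_{j+1}-v_j|^2+|v_j-v_{j-1}|^2,\qquad
\av{\phi}_y=\sum_jy'(j-X_n)\phi_j .
$$
Starting from $x_*$ at the last grid time before $t_*$, let $X$ be
piecewise affine with $\xi=\av{v_1}_y$ on each time step, where $v_1$ is
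the first component. This curve is admissible. Interpolate
$\eta(U_j^n|V_j^n)$ and $q(U_j^n|V_j^n)$ as in \eqref{balance}, to get
fields $P^V,J^V,S^V$. We claim that
\begin{equation}\label{SV}
\begin{aligned}
S^V={}&\nu^{-1}\Pi[\eta](V_j+v_\cdot)+D^2\eta(V_j)\bar U'\cdot\big(\xi v_j-f(U_j|V_j)\big)\\
&+O\big(\sigma\nabla_j^2+\sigma^2y'(|v_j|^2+\xi^2)+\sigma^{N+2}y'+h\big).
\end{aligned}
\end{equation}
Indeed, $\eta((\cH U)_j|(\cH V)_j)-\sum_i\eta_i(U_{j+i}|V_{j+i})$ equals
$$
\Pi[\eta](U)-\Pi[\eta](V)-\sum_i\big(\nabla\eta((\cH V)_j)-\nabla\eta(V_{j+i})\big)
\cdot\big(\mathcal M_i(U_{j+i})-\mathcal M_i(V_{j+i})\big),
$$
and it vanishes to second order at $v=0$. Expand it in the differences
$V_{j\pm1}-V_j=\pm\bar U'+O(\sigma^2y')$, with $v$ fixed. The term of
order zero is $\Pi[\eta](V_j+v_\cdot)$. For constant $v$, the term of
order one is $-\nu D^2\eta\,\bar U'\cdot f(U_j|V_j)$. The remainder is
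$O(\sigma y'\nabla_j(|v_j|+\nabla_j)+\sigma^2y'|v_j|^2)$. Next,
$U^{n+1}=\cH U^n+O(h)$, and by \eqref{profile}
$$
V^{n+1}=\cH V^n-\nu\xi\bar U'+O((\sigma^2|\xi|+\sigma^{N+2})y').
$$
Together with $(\cH U-\cH V)_j=v_j+O(\nabla_j+\sigma y'|v_j|)$, this
gives the term in $\xi$ and proves \eqref{SV}.

\smallskip\noindent\emph{Step 3: the weighted estimate.}
Let $a(x)=e^{C_1\sigma(1-y(x))}$. Integrating over $|x|<r_0$ gives
\begin{equation}\label{core}
\frac d{dt}\int aP^V+\cF_{r_0}=\int aS^V+\int a'J^V+O(\sigma^{N+2}).
\end{equation}
We estimate three contributions. In each we omit errors of size
$$
\sigma\big(C_1O(\kappa)+C\sigma^{1/2}\big)\av{|v|^2}_y+C\sigma\int\nabla^2
+C\sigma^{N+2}+Chr_0 .
$$

First, since $X'=\lambda_1^0+O(\kappa)$,
$$
\int a'J^V\le-\tfrac12C_1\sigma(\lambda_2^0-\lambda_1^0)\av{v_2^2}_y .
$$

Second, $D^2\eta\,r_1=(c_*,0)+O(\kappa)$ with
$c_*=1/\pa_{11}f_1(U_-)\in[\frac{10}{11},\frac{10}9]$. So the second term
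of \eqref{SV} contributes at most
$$
\sigma\big(-\tfrac{10}{11}\av{v_1}_y^2+\tfrac{11}{18}\av{v_1^2}_y
+C_0\av{|v||v_2|}_y\big),
$$
with $C_0$ structural.

Third, let
$Z=\sum_{|j-X_n|\le r_0/2}\frac14(v_{j+1}-v_{j-1})_1^2$. We have
$$
p_{1,0}(p_{1,1}+p_{1,-1})+4p_{1,1}p_{1,-1}=\lambda\nu-(\nu\lambda_1^0)^2 .
$$
By \eqref{variance}, the first term of \eqref{SV} therefore contributes at
most $-0.89\,bZ-c\int\nabla^2$. We now use the Legendre inequality
$$
\int_0^1\phi^2dy-\Big(\int_0^1\phi\,dy\Big)^2\le\frac12\int_0^1y(1-y)\phi_y^2\,dy
=\frac{b+O(\sigma)}\sigma\int\phi_x^2\,dx .
$$
Take for $\phi$ the affine interpolant of the values
$\frac12(v_j+v_{j+1})_1$ at the interfaces of the cells in $Z$, extended
by constants. Then $\int\phi_x^2=Z$ and $\phi=v_{j,1}+O(\nabla_j)$ on
these cells. So $\sigma(\av{v_1^2}_y-\av{v_1}_y^2)\le bZ$, up to the
omitted errors.

Since $0.89-\frac{11}{18}>\frac14$, the choice of $C_1$, $\kappa$ and
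$\sigma_0$ turns \eqref{core} into
\begin{equation}\label{KV}
\int_I\Big(\cF_{r_0}+c\sigma(\av{|v|^2}_y+\xi^2)+c\int_{|x|<r_0}\nabla^2\Big)dt
\le C(\sigma^{N+2}+hr_0)|I|+Cr_0 .
\end{equation}
This gives the first claim.

For the second claim, note that $V=U_\pm+O(e^{-c/\sigma})$ for
$\pm x\ge r_0/4$. Up to such errors and $O(\Lambda hr_0)$ per unit time,
$$
\cG_{r_0/2}\le C\Lambda\Big(\av{|v|^2}_y+r_0\int\nabla^2\Big),\qquad
\int_I\cG_{r_0}\le\int_I\cG_{r_0/2}+C\Lambda\int_I\!\int\nabla^2+C\Lambda r_0 .
$$
Thus, for $\theta=\sigma^{N/200}$, the positive terms in \eqref{KV}
absorb $\theta(\cG_{r_0}+\Lambda^3\xi^2)$. We then pass to the radius
$\sigma^{-200N}$ by \eqref{mono}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{improve}]
Let $X,r,\theta$ be given by $H(d)$, and let $r',\theta'$ correspond to
$d'=d^{1.02}$. We use the parameters
$$
R=r'/8,\qquad L=d^{-0.04}R,\qquad D=d^{0.99},\qquad A=d^{0.3},\qquad B=d^{0.1}.
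$$
Note that $r/R=8d^4$ and $\theta'\le\Lambda^{-20}\theta$. Extend $X$ with
slope $s$, and let $\tilde X(t)$ be its average over $[t-R,t+R]$. This
curve is admissible and $|\tilde X-X|\le R$. All fluxes below refer to
$X$. By \eqref{mono}, applied from $(X,4R)$ to $(\tilde X,8R)$, it
suffices to prove
\begin{equation}\label{goal}
\int_I\big(\cF_{4R}+\theta'(\cG_{4R}+\Lambda^3\tilde\xi^2)\big)dt\le\tfrac12d'|I|+CL .
\end{equation}

\smallskip\noindent\emph{Step 1: good and bad time windows.}
Let $\chi_i(t)=(1-|t/L-i|)_+$ and $\av F_i=L^{-1}\int\chi_iF\,dt$. Let
$\mathsf N_i$ be the mean $\av{\cdot}_i$ of the integrand in
\eqref{goal}. That integrand is bounded. So, at a cost $CL$, we only need
to sum $L\mathsf N_i$ over the $i$ with $[(i-4)L,(i+4)L]\subset I$.
Define
$$
m_i=\Big\langle\int_{r<|x|<4R}\mu\,dx\Big\rangle_i,\qquad
E_i=\sup_{r+2\le|x|\le4R-2}\av{|v(x)|^2}_i+\av{\xi^2}_i+m_i+d^2,
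$$
and $\bar E_i=\sum_{|j-i|\le3}E_j$. By \eqref{mono}, $E_j\le C$. For $x$
in the above range, $\av{\mu(x)}_i\le m_i$.

Move $\cG$ from $r$ to $x$, using $|S[\eta^\sharp_\pm]|\le C\Lambda\mu$,
and apply \eqref{coerc}. This gives
$$
E_i\le\av{\cG_r+\Lambda^3\xi^2}_i+3\Lambda^3m_i+d^2+C\Lambda(R/L)\bar E_i .
$$
Since $\chi_i$ is an average of indicators of intervals, $H(d)$ gives
$\av{\cF_r+\theta(\cG_r+\Lambda^3\xi^2)}_i\le2d$. By \eqref{mono},
$$
\av{\cF_{4R}}_i\le\av{\cF_r}_i-cm_i+ChR+C(R/L)\bar E_i .
$$
Also $\av{\cG_{4R}}_i\le C\Lambda\bar E_i$ and
$\av{\tilde\xi^2}_i\le\bar E_i$. Altogether,
\begin{equation}\label{old}
\mathsf N_i\le3d-\theta E_i+C\Lambda^3\theta'\bar E_i .
\end{equation}

Call $i$ \emph{bad} if $E_j>D$ for some $j$ with $|j-i|\le3$, and
\emph{good} otherwise. For bad $i$ we have $d\le\theta'\bar E_i$, and the
largest term of $\bar E_i$ has a bad index. Hence
$\sum_{\rm bad}\bar E_i\le49\sum_{\rm bad}E_i+C$, where $C$ accounts for
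the ends of $I$. By \eqref{old}, $\sum_{\rm bad}\mathsf N_i\le C$.

Let $\err$ denote any quantity that is $O(\Lambda d^{1.03})$. Such a
quantity is at most $d'/2$, so it remains to show that
$\mathsf N_i\le\err$ for good $i$. We take $i=0$ and drop the index. For
$r+2\le|x|\le4R-2$, we then have
\begin{equation}\label{good}
\int_{-3L}^{3L}(|v|^2+\xi^2+\mu)(t,x)\,dt+\int_{-3L}^{3L}\int_{r<|x'|<4R}\mu\le CLD .
\end{equation}

Put $\ell=r^{1/8}=d^{-25}$. Let $e(t,x)$ be $\ell^{-1}$ plus the
oscillation of $U_h$ on the ball of radius $C\ell$ around $(t,X(t)+x)$.
Then $\sqrt\mu\le Ce$. The square of this oscillation is at most
$C\ell\iint\mu$, the integral being over a ball twice as large. So $e$
has mean $O(d^{25})$ on $\{|t|\le2L,\ 2r\le|x|\le x_1\}$, both for
$x_1=3r$ and for $x_1=2R$. Fix $x_0\in[2r,3r]$ such that
$e(\cdot,\pm x_0)$ has mean $O(d^{25})$ on $|t|\le2L$, and write
$$
\avv F=\frac1{R-x_0}\int_{x_0}^R\av{F(x)}\,dx .
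$$

\smallskip\noindent\emph{Step 2: cubic terms are negligible.}
Let $\phi_1,\phi_2\ge0$ be bumps of integral $1$ at scale $B$, supported
in $(B,2B)$ and $(3B,4B)$. Let $(\vartheta^m,q^m)$ be the pairs
\eqref{kin} with $k_1=0$. They are $O(|v|^2/B^2)$ and have $C^2$ norm
$O(B^{-2})$. By Lemma~\ref{entropies},
$$
\vartheta^m\ge0,\qquad
\vartheta^1q^2-\vartheta^2q^1\ge cB\,\mathbf 1_{\{z>4B\}} .
$$
Let $\varphi$ be a product cutoff, equal to $1$ on
$\{|t|\le3L/2,\ 3r\le x\le R\}$ and supported in
$\{|t|\le2L,\ 2r\le x\le2R\}$. Set
$(P^m,J^m)=\varphi\,(P,J)[\vartheta^m]$. By \eqref{good}, the divergence
of this field has $L^1$ norm $n_m\le CLD/B^2$. Moreover
$\sup_t\int P^m\,dx\le n_m$. Testing the second divergence against
$\int_{-\infty}^xP^1$ gives
$$
\Big|\iint(P^1J^2-P^2J^1)\Big|\le2n_1n_2 .
$$
The integrand equals
$\varphi^2(\vartheta^1q^2-\vartheta^2q^1)(U_h)+O(e/B)$. So $\{z>4B\}$
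occupies a fraction at most $C(L/R)D^2B^{-5}=Cd^{1.44}$ of the set
$\{\varphi=1\}$. The same holds for $-z$, for $\pm w$, and on the left
side. Hence the mean of $(|v|+|\xi|)|v|^2$ over
$\{|t|\le3L/2,\ x_0\le|x|\le R\}$ is at most
\begin{equation}\label{cubic}
C(BD+d^{1.44})=\err .
\end{equation}

\smallskip\noindent\emph{Step 3: the incoming waves.}
Let $w_\pm,z_\pm$ be the values of $w,z$ at $\pm x_0$. A superscript $B$
denotes truncation to $[-B,B]$. Let $\mathsf H(w)=\int_0^wk^B\,dk$, so
that $(w^B)^2\le2\mathsf H(w)\le w^2$. The entropy \eqref{kin} of the
first family with $\phi(k)=k^B$ and $k_1=0$ satisfies $S\le CB\mu$,
$P=O(|v|^2+\mu)$ and
$$
J=\Theta_0(U_\pm)\big(\lambda_1(U_\pm)-s\big)\mathsf H(w)+O\big(B(|v|^2+\xi^2)+e\big).
$$
The same holds for the second family. We have
$\pm(s-\lambda_1(U_\pm))\ge\sigma/3$ and $\lambda_2(U_-)-s\ge c$.
Integrate the balance law against $\chi$ between $\pm x_0$ and $\pm x$,
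and average over $x$. The errors are $O((B+R/L)D/\sigma)$, and we get
\begin{equation}\label{incoming}
\av{(w_\pm^B)^2}\le\avv{w(\pm x)^2}+\err,\qquad
\av{(z_-^B)^2}\le\avv{z(-x)^2}+\err .
\end{equation}

\smallskip\noindent\emph{Step 4: conservation across the shock.}
Integrate the balance law of $\hat U$ over $|x|<x_0$. With
$r_1^\pm=\pa_wU$, $r_2^\pm=\pa_zU$ and $\lambda_i^\pm$ evaluated at
$U_\pm$, we find
$$
\sum_\pm\pm\big((\lambda_1^\pm-s)w_\pm r_1^\pm+(\lambda_2^\pm-s)z_\pm r_2^\pm\big)
-\xi(U_+-U_-)=\pa_tO(r)+O(\mathcal R).
$$
Here $\pa_tO(r)$ is the derivative of a function bounded by $Cr$, and
$$
\mathcal R=\sum_\pm\big((|v|^2+\xi^2)/B+e\big)(t,\pm x_0)
$$
has mean $O(D/B)$. The relation remains true if $w_\pm$ and $z_-$ are
truncated. The direction of $U_+-U_-$ differs from those of $r_1^\pm$ by
$O(\sigma)$, and $r_2^-=r_2^++O(\sigma)$. Solving for $z_+$ and $\xi$, we
obtain
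\begin{equation}\label{RH}
\begin{gathered}
z_+=G+\pa_tO(r)+O(\mathcal R),\qquad
G=(1+O(\sigma))z_-^B+O(\sigma^2)w_-^B+O(\sigma^2)w_+^B,\\
\sigma\xi=O(|z_-^B|+|w_-^B|+|w_+^B|)+\pa_tO(r)+O(\mathcal R).
\end{gathered}
\end{equation}
The constants in $G$ are structural. Let
$\mathcal A=\avv{z(-x)^2+w(-x)^2+w(x)^2}$. Average the last relation over
$[t-R,t+R]$, where $\mathcal R$ contributes at most $CLD/(RB)$. With
\eqref{incoming}, this gives
\begin{equation}\label{Gxi}
\av{G^2}\le(1+C_0\sigma)\avv{z(-x)^2}+C\sigma^3\mathcal A+\err,\qquad
\sigma^2\av{\tilde\xi^2}\le C\mathcal A+\err,
\end{equation}
with $C_0$ structural.

\smallskip\noindent\emph{Step 5: the outgoing wave.}
Relation \eqref{RH} controls $z_+$ only weakly, since $\pa_tO(r)$ may
carry the oscillations emitted by the shock. We prove that nevertheless
\begin{equation}\label{outgoing}
\avv{z(x)^2}\le\av{G^2}+\err .
\end{equation}
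We treat $x\in[x_0,R]$ as the evolution variable.

Multiply $(\Theta_k,\Xi_k)$ by a positive function of $k$ so that
$\Xi_k-s\Theta_k=1$ at $U_+$. Define
$$
\Sigma_k(U)=\int_k^z\Theta_{k'}\,dk',\qquad
\Gamma(k,U)=\int_0^k(\Theta_0\Xi_{k'}-\Theta_{k'}\Xi_0)(U)\,dk',\qquad
\bar\Gamma=\Gamma(\cdot,U_+).
$$
By Lemma~\ref{entropies}, $\bar\Gamma(k)=\gamma k^2/2+O(|k|^3)$ with
$\gamma\ge c$. Also $\Gamma(k,U_h)=\bar\Gamma(k)+O(k^2|v|)$.

In this step we mollify all the fields $\hat\vartheta,\hat q,S,\mu$ at
scale $\ell$ before passing to the moving frame. The balance laws and the
bounds on $\mu$ are preserved. Let $(P_*,J_*)$, $(P_k,J_k)$ and
$(\pi_k,\varrho_k-d^2)$ be the fields $(P,J)$ of the entropies
$\Theta_0$, $\Sigma_k$ and $|\Sigma_k|$. Their sources satisfy
$|S_*|+|S_k|+|\pa_kS_k|\le C\mu$ and $S[|\Sigma_k|]\le C\mu$.

Each field differs by $O(e)$ from its pointwise expression in $U_h$. It
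also differs by $O(1/\ell)$ from the mollification of that expression,
with $X'(t)$ frozen. This is because $\hat\vartheta-\vartheta(U_h)$ and
$\hat q-q(U_h)$ are averages of differences of translates, by distances
$O(1)$, of bounded functions. Since $\Xi_k-X'\Theta_k\ge c$, we deduce
\begin{equation}\label{fields}
\begin{gathered}
J_*\ge c,\qquad -\pa_kJ_k\ge c,\qquad \varrho_k\ge|J_k|+d^2/2,\qquad|P_k|\le C\varrho_k,\\
|\pi_kJ_k-\varrho_kP_k|\le C(d^2\varrho_k+e),\qquad
J_*P_k-P_*J_k=\Gamma(k,U_h)-\Gamma(z,U_h)+O(e).
\end{gathered}
\end{equation}
Likewise, \eqref{good} gives $\int_{-2L}^{2L}J_0^2\,dt\le CLD$ for every
$x$.

Let $\tau(x)=(1+d^{0.04})R-x$ and let $k_0$ be a small constant. For
$|t|\le3L/2$ and $t'$ in $\mathcal I=[t-A\tau,t+A\tau]$, define
$$
W(x,t,t')=\min_{|k|\le k_0}\Big\{\int_t^{t'}J_k(t'',x)\,dt''+\tau\bar\Gamma(k)\Big\}.
$$
The expression in braces has second derivative at least $c\tau$ in $k$,
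and first derivative $O(A\tau)$ at $k=0$. So the minimizer $k(x,t,t')$ is
unique and interior, and $|k|\le CA$. Put
$M(t,x)=\int_{\mathcal I}\mu\,dt'$. Differentiating the optimality
condition gives
\begin{equation}\label{gradk}
|\nabla_{x,t,t'}k|\le C(1+M)/\tau .
\end{equation}
Furthermore,
$\int_{\mathcal I}|J_0|\le C(A\tau LD)^{1/2}\le Cd^{0.005}A^2\tau$. Thus
$W\le CA^2R$. Testing with $k=\pm cA$ shows that $W\le-cA^2\tau$ at the
two ends of $\mathcal I$. Also $W=0$ at $t'=t$.

Let $\mathsf D=\pa_x+(P_*/J_*)(t,x)\pa_t$. The envelope theorem,
$\pa_xJ_k=S_k-\pa_tP_k$ and \eqref{fields} give
\begin{equation}\label{DW}
\pa_{t'}W=J_k(t'),\qquad
\mathsf DW=-P_k(t')-\frac{\Gamma(z,U_h)}{J_*}+O\big(A^2(|v|+|\xi|)+e+M\big).
\end{equation}
Here and below, terms without an argument are evaluated at $(t,x)$.

We replace the maximum of $W$ over $t'$ by a smoothed version. With
$\beta=d^5R$, set
$$
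Y=\int_{\mathcal I}\exp(W/\beta)\,\varrho_k(t',x)\,dt',\qquad
\Phi=\beta\log(Y/\beta).
$$
Since $\varrho_k\ge|\pa_{t'}W|$, we have
\begin{equation}\label{soft}
Y\ge\tfrac12\beta\exp(\max_{t'}W/\beta),\qquad
-\beta\le\Phi\le\max_{t'}W+C\beta|\log d| .
\end{equation}
Differentiate $Y$, use $\pa_x\varrho_k+\pa_t\pi_k\le C\mu$, and integrate
by parts in $t'$. As $\varrho_k$ and $\pi_k$ are Lipschitz in $k$, we get
$$
\beta\,\mathsf DY\le\int_{\mathcal I}\exp(W/\beta)\Big(\varrho_k\mathsf DW+\pi_k\pa_{t'}W
+C\beta\big(\mu(t')+|\nabla k|\big)\Big)dt'+C\beta\exp(-cA^2\tau/\beta).
$$
By \eqref{DW} and \eqref{fields}, the terms $-\varrho_kP_k+\pi_kJ_k$ at
$t'$ are bounded by $C(d^2\varrho_k+e(t'))$. For the terms in $\mu(t')$
and $e(t')$, use $\exp(W/\beta)\le2Y/\beta$. For the term in $\nabla k$,
use \eqref{gradk}, $\varrho_k\ge d^2/2$ and $\beta/\tau\le d^4$. Dividing
by $Y$, we obtain
\begin{equation}\label{DPhi}
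\mathsf D\Phi\le-\frac{\Gamma(z,U_h)}{J_*}
+C\Big(A^2(|v|+|\xi|)+e+M+d^2+\frac1\beta\int_{\mathcal I}e\,dt'\Big).
\end{equation}

Let $\tilde\chi=\chi(t-\Theta_0(U_+)(x-x_0))$. Then
$$
\frac d{dx}\int\tilde\chi J_*\Phi\,dt=\int\tilde\chi J_*\mathsf D\Phi\,dt
+\int\Phi\big(\tilde\chi S_*+\pa_t\tilde\chi\,(P_*-\Theta_0(U_+)J_*)\big)dt .
$$
Here $|\Phi|\le CA^2R$, and both $P_*-\Theta_0(U_+)J_*$ and $J_*-1$ are
$O(|v|+|\xi|+e)$. Integrate over $[x_0,R]$, insert \eqref{DPhi} and
\eqref{soft}, and divide by $RL$. By \eqref{good}, the error terms amount
to
$$
O\big(A^2\sqrt D+AD+d^2+d^{25}AR/\beta\big)=\err .
$$
Replacing $\tilde\chi$ by $\chi$ costs $O(DR/L)=\err$. Since
$\Gamma(z,U_h)=\gamma z^2/2+O(|v|^3)$, \eqref{cubic} yields
\begin{equation}\label{drift}
\frac\gamma2\avv{z(x)^2}\le\frac1R\av{\max_{t'}W(x_0,\cdot,t')}+\err .
\end{equation}

It remains to bound $W$ at $x_0$. There,
$J_k=z_+-k+O(\mathcal R+|k|(|v|+|\xi|))$. Choose
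$k=(t'-t)/(\gamma\tau)$ and use \eqref{RH}. For a constant
$\tau_1=\gamma R(1+O(d^{0.04}))$, we get
$$
W\le\int_t^{t'}G-\frac{(t'-t)^2}{2\tau_1}+Cr
+C\int_{\mathcal I}\big(\mathcal R+A(|v|+|\xi|)\big).
$$
The last two terms contribute $O(r/R+AD/B+A^2\sqrt D)=\err$ to
\eqref{drift}. Set $G=0$ for $|t|>2L$ and define
$$
\mathsf u(\tau',t)=\sup_{t'\in\R}\Big\{\int_t^{t'}G-\frac{(t'-t)^2}{2\tau'}\Big\}.
$$
By the Hopf--Lax formula, $\mathsf u(0,\cdot)=0$ and
$\pa_{\tau'}\mathsf u=\mathsf g^2/2$, where $\mathsf g$ is the entropy
solution of $\pa_{\tau'}\mathsf g-\pa_t(\mathsf g^2/2)=0$ with the
bounded datum $G$. Its quadratic entropy inequality gives
$\av{\mathsf g^2}\le\av{G^2}+CDR/L$ for $\tau'\le\tau_1$. Hence
$$
\av{\mathsf u(\tau_1,\cdot)}\le\tfrac12\gamma R\,(\av{G^2}+\err),
$$
and \eqref{drift} gives \eqref{outgoing}.

\smallskip\noindent\emph{Step 6: conclusion.}
Let $c_i^\pm=\frac12|\lambda_i^\pm-s|\,D^2\eta(U_\pm)(r_i^\pm,r_i^\pm)$.
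Then $c_1^\pm\ge c\sigma$, $c_2^\pm\ge c$ and $c_2^+=c_2^-(1+O(\sigma))$,
with structural constants. Expanding the fluxes and using \eqref{cubic},
we find
$$
\avv{\cF_x}=c_2^+\avv{z(x)^2}-c_1^+\avv{w(x)^2}
-e^{C_1\sigma}\big(c_2^-\avv{z(-x)^2}+c_1^-\avv{w(-x)^2}\big)+\err .
$$
By \eqref{outgoing}, \eqref{Gxi} and the choice of $C_1$, this is at most
$-c\sigma\mathcal A+\err$. The same estimates give
$\avv{\cG_x}+\Lambda^3\av{\tilde\xi^2}\le C\Lambda^4(\mathcal A+\err)$.
Finally, apply \eqref{mono} from $x$ to $4R$ with $\theta'$, and average
over $x\in[x_0,R]$. Since $\theta'\le\Lambda^{-20}$,
$$
\mathsf N_0\le(-c\sigma+C\theta'\Lambda^4)\mathcal A+\err\le\err .
$$
This proves \eqref{goal}, and hence the lemma.
\end{proof}

\section{Application to the $p$-system with damping}

Fix $\varepsilon>0$ and $\tau_*>0$. Assume that $p$ is smooth near
$\tau_*$, with $p'(\tau_*)<0$ and $p''(\tau_*)\ne0$. Then \eqref{psys}
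satisfies the assumptions of Section 2 at $U_*=(\tau_*,0)$, with
$$
f(\tau,u)=\big(-u,\ p(\tau)/\varepsilon^2\big),\qquad
g(\tau,u)=\big(0,\ -\alpha u/\varepsilon^2\big).
$$
Theorem~\ref{main} therefore applies whenever
$\lambda>\sqrt{-p'(\tau_*)}/\varepsilon$ and $\lambda\Delta t/h<1$. For
$\varepsilon=1$ and such a constant $\lambda$, \eqref{scheme} is the
fully discrete scheme used in the experiments of \cite[Section 4]{BBM}.
The case $\alpha=0$ is isentropic gas dynamics in Lagrangian coordinates.

In case (ii), compact support is not essential, because both the scheme
and the equation propagate at finite speed. If $\sup|U_0-U_*|+\TV(U_0)$
is small, we may replace $U_0$ by $U_*$ outside a large interval. Then
\eqref{rate} holds with the $L^1$ norm taken on any bounded interval.
This covers, in particular, small Riemann data and their $BV$
perturbations.

\end{document}
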